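\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Est}{E_{\mathrm{st}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
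\numberwithin{equation}{section}

\title{Hodge numbers of T-dual abelian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two Calabi--Yau varieties fibred in abelian varieties have the same stringy Hodge numbers, twisted by Brauer classes, as soon as their generic fibres are twisted Fourier--Mukai partners. Nothing is assumed about the singular fibres. If the varieties are smooth and the Brauer classes are unramified, the two fibrations have the same decomposition theorem. As applications, we obtain new cases of the derived invariance of Hodge numbers in every dimension, and we describe how the Hodge numbers of an abelian fibration depend on its class as a torsor.
\end{abstract}

\maketitle

Let $f\colon X\to B$ be a projective morphism of complex varieties whose general fibre is an abelian variety. The generic fibre is then a torsor under an abelian variety over $\CC(B)$. \emph{T-duality} replaces this torsor with a moduli space of sheaves on it, for instance with its Picard variety. A universal sheaf exists only up to a twist, so the natural objects to dualise are pairs $(X,\alpha)$, where $\alpha$ is a Brauer class, or B-field. The dual pair $(Y,\beta)$ is determined only over the generic point of $B$, and the singular fibres of $X$ and $Y$ may look very different.

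Nevertheless, T-dual Calabi--Yau varieties are expected to have the same Hodge numbers. One source of this expectation is mirror symmetry. Hausel and Thaddeus \cite{HT} observed that the Hitchin systems for $\mathrm{SL}_n$ and $\mathrm{PGL}_n$ are T-dual, and conjectured that their twisted stringy Hodge numbers agree. Groechenig, Wyss and Ziegler proved the conjecture by $p$-adic integration \cite{GWZ}; see also \cite{LW}. Their theorem applies to dual pairs of abstract Hitchin systems. These are orbifolds which, outside codimension two, are torsors under isogenous smooth group schemes, and whose general fibres are dual abelian varieties.

A second source is the theory of Fourier--Mukai transforms. T-duality often extends to an equivalence between the derived categories of the total spaces \cite{BM,Cal,DP}. A question usually attributed to Kontsevich, and refined by Orlov \cite{OrlovMotives}, asks whether Hodge numbers are derived invariants. The answer is positive in dimension at most three \cite{PS} and for varieties of general type \cite{Kawamata}, and negative in positive characteristic \cite{AB}.

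Here we confirm the expectation for all abelian fibrations on Calabi--Yau varieties with Gorenstein canonical singularities; see Theorem \ref{thm:main}. The fibrations need not be flat or have reduced fibres, the singularities need not be quotient singularities, and the B-fields need not be trivial on the general fibre. Any twisted Fourier--Mukai equivalence between the generic fibres is allowed, and it need not extend to the total spaces.

\section{Main results}\label{sec:main}

\subsection{T-duality and stringy Hodge numbers}
A variety $X$ is \emph{Calabi--Yau over $B$} if it has Gorenstein canonical singularities and comes with a projective surjective morphism $f\colon X\to B$ such that $\omega_X$ is trivial Zariski locally over $B$. We allow $B$ to be a point.

In Section \ref{sec:stringy} we attach to every class $\alpha\in\Br(\CC(X))$ a \emph{twisted stringy E-function}
\[\Est(X,\alpha)\in\QQ(u,v).\]
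It is given by Batyrev's formula on a log resolution, with coefficients in the local systems defined by the residues of $\alpha$. If $\alpha$ is \emph{unramified}, i.e.\ it extends to a resolution of $X$, we recover the stringy E-function $\Est(X)$ of \cite{Batyrev1}. If moreover $X$ is smooth and projective, this is $\sum(-1)^{i+j}h^{i,j}(X)u^iv^j$. For a locally closed subset $Z\subseteq B$, we write $\Est(X,\alpha)_Z$ for the contribution of $f^{-1}(Z)$.

\begin{defn}[T-duality]\label{def:T}
Let $X$ and $Y$ be Calabi--Yau over $B$, with $\alpha\in\Br(\CC(X))$ and $\beta\in\Br(\CC(Y))$. The pairs $(X,\alpha)$ and $(Y,\beta)$ are \emph{T-dual} if there are a finitely generated extension $K$ of $\CC(B)$ and torsors $T,T'$ under abelian varieties over $K$ such that:
\begin{enumerate}
\item $\CC(X)\simeq K(T)$ and $\CC(Y)\simeq K(T')$ as extensions of $\CC(B)$;
\item under these isomorphisms, $\alpha\in\Br(T)$ and $\beta\in\Br(T')$;
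\item there is a Fourier--Mukai equivalence $D^b(T,\alpha)\simeq D^b(T',\beta)$ over $K$.
\end{enumerate}
\end{defn}

In the basic case $K=\CC(B)$, and $T,T'$ are the generic fibres. Larger fields $K$ cover fibrations which are only rational maps.

\begin{thm}[Invariance under T-duality]\label{thm:main}
If $(X,\alpha)$ and $(Y,\beta)$ are T-dual, then
\[\Est(X,\alpha)_Z=\Est(Y,\beta)_Z\]
for every locally closed subset $Z\subseteq B$. In particular $\Est(X,\alpha)=\Est(Y,\beta)$.
\end{thm}

When $T$ is a point and $\alpha=0$, this is the birational invariance of the stringy Hodge numbers of Calabi--Yau varieties, due to Batyrev and Kontsevich \cite{Batyrev1,Batyrev2}; see also \cite{Ito}. For smooth varieties the equality lifts to constructible complexes.

\begin{thm}[Decomposition theorem of T-dual fibrations]\label{thm:smooth}
Let $f\colon X\to B$ and $g\colon Y\to B$ be Calabi--Yau over $B$, with $X$ and $Y$ smooth. Let $\alpha\in\Br(X)$ and $\beta\in\Br(Y)$. If $(X,\alpha)$ and $(Y,\beta)$ are T-dual, then
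\[Rf_*\CC_X\simeq Rg_*\CC_Y\qquad\text{in }D^b_c(B,\CC).\]
If $B$ is projective, then $h^{i,j}(X)=h^{i,j}(Y)$ for all $i,j$.
\end{thm}

Thus $f$ and $g$ have the same supports and the same perverse numbers, and their fibres over any point have the same Betti numbers.

\subsection{Dependence on the torsor}
Let $T$ be a torsor under an abelian variety $A$ over $K$, and let $\hat A=\Pic^0_{T/K}$. The universal line bundle on $T\times\hat A$ is twisted by a class $\beta_T\in\Br(\hat A)$, which vanishes if $T$ is trivial. A \emph{Calabi--Yau model} of $T$ is a variety which is Calabi--Yau over $B$ and has function field $K(T)$.

\begin{cor}\label{cor:torsor}
Let $X$ be a Calabi--Yau model of $T$.
\begin{enumerate}
\item If $Y$ is a Calabi--Yau model of $\hat A$, then $\Est(X)=\Est(Y,\beta_T)$. In particular, an abelian fibration with a rational section and its dual fibration have the same stringy E-function.
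\item If $X'$ is a Calabi--Yau model of a torsor generating the same subgroup of $H^1(K,A)$ as $T$, then $\Est(X)=\Est(X')$.
\end{enumerate}
\end{cor}

So the Hodge numbers of $X$ depend on the torsor only through the residues of $\beta_T$. These residues cannot be ignored.

\begin{exa}
Let $S$ be a projective K3 surface with a symplectic involution $\iota$, and let $a$ be a point of order two on an elliptic curve $C$. Let $X$ be the quotient of $S\times C$ by $(s,x)\mapsto(\iota s,x+a)$, fibred over $B=S/\iota$. Let $S'\to B$ be the minimal resolution and $Y=S'\times\hat C$. Both $X$ and $Y$ are smooth with trivial canonical bundle, but $h^{1,1}(X)=13$ and $h^{1,1}(Y)=21$.

The class $\beta_T$ is the cup product of the double cover $S\to B$ with the double cover of $\hat C$ defined by $a$. It is ramified along eight disjoint divisors $D\simeq\mathbb P^1\times\hat C$, with residue a local system without cohomology. In Definition \ref{def:Est} each of them contributes
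\[(uv-1)E(D)\sum_{\nu>0\text{ even}}(uv)^{-\nu}=E(\hat C).\]
Hence $\Est(Y,\beta_T)=E(S/\iota)E(\hat C)=E(X)$, as predicted.
\end{exa}

\subsection{Applications to Fourier--Mukai partners}
A Fourier--Mukai equivalence which is linear over $B$ restricts to the generic fibres. Hence Theorem \ref{thm:smooth} answers Kontsevich's question, in any dimension and allowing twists, for all equivalences between Calabi--Yau manifolds which are linear over the base of abelian fibrations. If the fibration is defined by the canonical bundle, linearity is automatic.

\begin{cor}\label{cor:partners}
Let $X$ be a smooth projective variety, and let $f\colon X\to B$ be a surjective morphism to a normal projective variety whose general fibre is an abelian variety. Suppose that $\omega_X\simeq f^*L$, with $L$ or $L^{-1}$ ample. Then every smooth projective variety $Y$ with $D^b(Y)\simeq D^b(X)$ has the same Hodge numbers as $X$.
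\end{cor}

\begin{rmk}
We do not construct equivalences between the total spaces, nor isomorphisms of Hodge structures or motives. Our results do not address Kontsevich's question for arbitrary equivalences.
\end{rmk}

\subsection{Strategy}
We follow the plan of \cite{GWZ}: we integrate the Hasse invariant of the Brauer class over the $p$-adic points of $X$ and $Y$, and we compare the integrals one smooth fibre at a time. Such integrals were also studied on singular moduli spaces in \cite{COW}.

The main step is the identity
\[\int_{T(F)}\ee(\alpha(x))\,|\omega|=\int_{T'(F)}\ee(\beta(y))\,|\omega'|\]
for twisted Fourier--Mukai partners over a suitable $p$-adic field $F$; see Theorem \ref{thm:local}. If the kernel is a line bundle, this is essentially the argument of \cite{GWZ}, based on Tate duality. If the kernel has higher rank, the two abelian varieties need not be dual and may have different volumes. The two integrals are then Gauss sums over mutually orthogonal subgroups of a finite quadratic space. Poisson summation shows that they agree up to a phase, and a trace computation in a Heisenberg group shows that the phase is $1$.

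Two further points let us dispense with all hypotheses on the singular fibres. The volume forms of $X$ and $Y$ correspond automatically, because regular top forms are characterised by local square integrability. Moreover, the integrals can be evaluated on any log resolution.

\subsection{Outline}
\begin{itemize}
\item In Section \ref{sec:stringy} we define twisted stringy E-functions and compute the corresponding $p$-adic integrals.
\item In Section \ref{sec:katz} we show that the integrals determine the E-functions.
\item In Section \ref{sec:kernels} we describe the kernels of twisted equivalences between torsors.
\item In Sections \ref{sec:gauss} and \ref{sec:local} we evaluate a Gauss sum and prove the local identity.
\item In Section \ref{sec:proofs} we prove the results stated above.
\end{itemize}

\subsection{Notation}
Varieties are integral and quasi-projective, and resolutions are projective. We write $E(U)$ for the Hodge--Deligne polynomial of $H^*_c(U)$. Brauer groups are written additively, and twisted sheaves may be regarded as modules over Azumaya algebras. The kernel of a functor $D^b(T,\alpha)\to D^b(T',\beta)$ is twisted by $\beta-\alpha$. A Fourier--Mukai functor is an equivalence if and only if it is so after extending the ground field, since this can be checked on the units and counits of the kernels.

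The letter $F$ denotes a finite extension of $\QQ_p$, with ring of integers $\cO_F$, uniformiser $\varpi$, and residue field $\kappa$ of order $q$. We denote by $\ee\colon\Br(F)\to\CC^*$ an arbitrary \emph{injective} character. A top form $\omega$ on a smooth $F$-variety defines a measure $|\omega|$ on its $F$-points, for which nowhere dense closed subvarieties are negligible.

\section{Twisted stringy E-functions}\label{sec:stringy}

\subsection{Residues along strata}
Fix $m\geq1$ and set $\Lambda=\ZZ/m$. Let $R$ be a regular domain in which $2m$ is invertible, containing a primitive $2m$-th root of unity. Let $\widetilde X$ be smooth over $R$, with a relative simple normal crossing divisor $D=\bigcup_{i\in I}D_i$. Let $\alpha\in\Br(\widetilde X\setminus D)$ be killed by $m$, and lift it to $\tilde\alpha\in H^2(\widetilde X\setminus D,\mu_m)$.

For $J\subseteq I$, let $N_J$ be the torus bundle over $\widetilde X\setminus\bigcup_{i\notin J}D_i$ which parametrises generators $e_i$ of the line bundles $\cO(D_i)$, for $i\in J$. Write the canonical section of $\cO(D_i)$ as $t_ie_i$. The map $(t_i)\colon N_J\to\mathbb A^J_R$ is smooth. Its fibre $U_J$ over the origin is a torus bundle over the stratum
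\[D_J^\circ=\bigcap_{i\in J}D_i\setminus\bigcup_{i\notin J}D_i.\]
Let $j$ be the inclusion of $\{\prod t_i\neq0\}$ in $N_J$. By cohomological purity, the cup products of the Kummer classes $(t_i)$ give an isomorphism
\[\bigoplus_{J'\subseteq J}\mu_m^{\otimes(1-|J'|)}[-|J'|]\xrightarrow{\ \sim\ }(Rj_*\mu_m)|_{U_J}.\]
Hence the image of $\tilde\alpha$ in $H^2(U_J,Rj_*\mu_m)$ has a unique expression
\begin{equation}\label{eq:residue}
\alpha_0+\sum_{i\in J}\chi_i\cup(t_i)+\sum_{i<i'}c_{ii'}\cup(t_i)\cup(t_{i'}),
\end{equation}
with $\alpha_0\in H^2(U_J,\mu_m)$, $\chi_i\in H^1(U_J,\Lambda)$ and $c_{ii'}\in H^0(U_J,\mu_m^{\otimes-1})$. This expression is compatible with base change in $R$.

If $\tilde\alpha$ extends to $\widetilde X$, only $\alpha_0$ appears. Two lifts of $\alpha$ differ by the class of a line bundle, which extends to $\widetilde X$. So the $\chi_i$ depend only on $\alpha$, and they vanish if $\alpha$ extends to $\widetilde X$. For $\nu\in\ZZ^J_{>0}$, let $V_{J,\nu}\to U_J$ be the $\Lambda$-torsor of class
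\[\chi_\nu=\sum_{i\in J}\nu_i\chi_i.\]

\subsection{The definition}
For a complex quasi-projective scheme $V$ with an action of $\Lambda$ and a character $\psi$ of $\Lambda$, let $E_\psi(V)$ be the Hodge--Deligne polynomial of the $\psi$-eigenspace of $H^*_c(V,\CC)$. Let $\psi_0(k)=\exp(2\pi\sqrt{-1}\,k/m)$.

Let $X$ be Calabi--Yau over $B$, of dimension $n$, and let $\alpha\in\Br(\CC(X))$ be killed by $m$. Choose a resolution $\pi\colon\widetilde X\to X$ and a simple normal crossing divisor $D$, containing the exceptional locus, such that $\alpha$ extends to $\widetilde X\setminus D$. Write
\[K_{\widetilde X}=\pi^*K_X+\sum_{i\in I}(a_i-1)D_i,\qquad a_i\in\ZZ_{>0},\]
and set $a\cdot\nu=\sum_{i\in J}a_i\nu_i$.

\begin{defn}\label{def:Est}
For a locally closed subset $Z\subseteq B$, we set
\[\Est(X,\alpha)_Z=\sum_{J\subseteq I}\ \sum_{\nu\in\ZZ_{>0}^J}E_{\psi_0}(V_{J,\nu}\times_BZ)\,(uv)^{-a\cdot\nu}.\]
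\end{defn}

The torsor $V_{J,\nu}$ depends only on $\nu$ modulo $m$. Summing geometric series, we see that the expression is a rational function. It does not change if $m$ is replaced by a multiple, and we show in Corollary \ref{cor:independent} that it does not depend on $(\widetilde X,D)$. If all the $\chi_i$ vanish, it becomes Batyrev's formula
\[\sum_JE(D_J^\circ\times_BZ)\prod_{i\in J}\frac{uv-1}{(uv)^{a_i}-1}.\]

\subsection{\texorpdfstring{$p$}{p}-adic integrals}\label{sec:integrals}
Suppose now that $\omega_X$ is generated by a global form $\Omega_X$. A \emph{model} of our data is a descent of
\[\widetilde X\to B,\quad Z,\quad D,\quad\alpha,\quad\Omega_X\]
to a finitely generated subring $R\subset\CC$ as above, smooth over $\ZZ$, such that $\widetilde X\to B$ is projective and $\operatorname{div}\Omega_X=\sum(a_i-1)D_i$ on $\widetilde X$. Models exist, and $R$ can be enlarged at will. We keep the same letters for the objects over $R$.

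Fix a homomorphism $R\to\cO_F$. For $b\in B(\kappa)$, let $\Delta_b\subseteq B(\cO_F)$ be the set of points which reduce to $b$, and set
\[I_X(b)=\int_{x\in\widetilde X(F),\ f(x)\in\Delta_b}\ee(\alpha(x))\,|\Omega_X|.\]
The integrand is locally constant outside $D$. By properness, the domain of integration is contained in $\widetilde X(\cO_F)$, so it has finite measure.

Evaluation on Frobenius identifies $H^1(\kappa,\Lambda)$ with $\Lambda$. By local class field theory,
\[\psi(\chi)=\ee(\chi\cup(\varpi))\]
is then a faithful character of $\Lambda$. Every faithful character arises in this way from some $\ee$.

\begin{prop}\label{prop:integral}
We have
\[I_X(b)=q^{-n}\sum_{J\subseteq I}\ \sum_{\nu\in\ZZ^J_{>0}}q^{-a\cdot\nu}\sum_{w\in U_J(\kappa),\ w\mapsto b}\psi(\chi_\nu(w)).\]
\end{prop}

\begin{proof}
Let $x\in\widetilde X(\cO_F)$ be a point not contained in $D$. Let $\nu_i$ be its order of contact with $D_i$, and let $J=\{i:\nu_i>0\}$. There is a unique lift $\tilde x\in N_J(\cO_F)$ with $t_i(\tilde x)=\varpi^{\nu_i}$. Let $w\in U_J(\kappa)$ be its reduction.

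Choose \'etale coordinates centred at the reduction of $x$ and adapted to $D$. Prescribing $\nu$ and $w$ fixes the $i$-th coordinate modulo $\varpi^{\nu_i+1}$ for $i\in J$, and the other coordinates modulo $\varpi$. So the set of points with given $\nu$ and $w$ has measure
\[q^{-n-\sum\nu_i}\cdot q^{-\sum(a_i-1)\nu_i}=q^{-n-a\cdot\nu}.\]

The point $\tilde x$ factors through the henselisation $N^h$ of $N_J\otimes_R\cO_F$ at $w$. The cohomology of a henselian local scheme is that of its closed point. Hence the pullback of $\tilde\alpha$ to $N^h[1/\prod t_i]$ is given by \eqref{eq:residue}, with coefficients evaluated at $w$. Now restrict to the generic point of $\tilde x$. The first term vanishes since $H^2(\kappa,\mu_m)=0$. The last terms vanish since $(\varpi)\cup(\varpi)=(\varpi)\cup(-1)$ and $-1$ is an $m$-th power. Therefore $\alpha(x)=\chi_\nu(w)\cup(\varpi)$.
\end{proof}

\section{Character sums and Hodge numbers}\label{sec:katz}

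We use the following theorem of Katz \cite[Thm 6.1.2]{Katz}. Let $\gamma$ be a $\ZZ$-linear combination of separated schemes of finite type over a finitely generated ring $R\subset\CC$. If $\#\gamma(\kappa)=0$ for every homomorphism from $R$ to a finite field $\kappa$, then $E(\gamma_\CC)=0$.

We need a version which involves only the faithful characters of $\Lambda$. For a quasi-projective $R$-scheme $V$ with an action of $\Lambda$, set
\[N_\psi(V,\kappa)=\frac1m\sum_{k\in\Lambda}\psi(k)\,\#\{x\in V(\bar\kappa):\operatorname{Frob}(x)=k\cdot x\}.\]
If $V\to U$ is a torsor of class $\chi$, this is $\sum_{w\in U(\kappa)}\psi(\chi(w))$.

\begin{lem}\label{lem:katz}
Let $R$ be as in Section \ref{sec:integrals}, and let $\gamma$ be a $\ZZ$-linear combination of such schemes $V$. Suppose that $N_\psi(\gamma,\kappa)=0$ for all faithful $\psi$ and all $R\to\kappa$. Then $E_\psi(\gamma_\CC)=0$ for all faithful $\psi$.
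\end{lem}

\begin{proof}
We may assume that $m>1$. Let $V*V'$ be the quotient of $V\times V'$ by the antidiagonal action of $\Lambda$, with the residual action. By the K\"unneth formula and the trace formula, $E_\psi$ and $N_\psi$ are multiplicative for $*$. Moreover $E=\sum_\psi E_\psi$ and $\#V(\kappa)=\sum_\psi N_\psi(V,\kappa)$.

Let $\epsilon$ be the $*$-product of the classes $[\Lambda]-[\Lambda/\Lambda[\ell]]$ of constant schemes, over the primes $\ell\mid m$. Both $E_\psi(\epsilon)$ and $N_\psi(\epsilon,\kappa)$ equal $1$ if $\psi$ is faithful, and $0$ otherwise.

Let $C$ be the projective Fermat curve $x^m+y^m=1$, with $\Lambda$ acting on $y$ by roots of unity. Its holomorphic forms have the basis $x^{i-1}y^{k-m}dx$, with $i,k\geq1$ and $i+k<m$. So the nontrivial eigenspaces of $H^{1,0}(C)$ have the distinct dimensions $m-1-k$. In particular the polynomials $E_\psi(C)$, for $\psi$ faithful, are pairwise distinct.

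For every $l\geq0$ the class $\gamma*\epsilon*C^{*l}$ has vanishing point counts. Katz's theorem gives
\[\sum_{\psi\text{ faithful}}E_\psi(\gamma_\CC)\,E_\psi(C)^l=0,\]
and we conclude by the Vandermonde determinant.
\end{proof}

\begin{prop}\label{prop:comparison}
Let $X$ and $Y$ be Calabi--Yau over $B$, of the same dimension, with Brauer classes $\alpha,\beta$ and generators $\Omega_X,\Omega_Y$ of their canonical bundles. Suppose that for some models over a common ring $R$ we have $I_X(b)=I_Y(b)$ for all $R\to\cO_F$, all $\ee$ and all $b\in B(\kappa)$. Then $\Est(X,\alpha)_Z=\Est(Y,\beta)_Z$.
\end{prop}

\begin{proof}
Since $R$ is smooth over $\ZZ$, every homomorphism $R\to\kappa$ lifts to the Witt vectors of $\kappa$. Sum the formulas of Proposition \ref{prop:integral} over $b\in Z(\kappa)$, and sum the geometric series. After multiplying by a fixed nonzero polynomial in $q$, we get an identity $N_\psi(\gamma,\kappa)=0$ for all faithful $\psi$. Here $\gamma$ is a finite combination of products of affine spaces with the schemes $V_{J,\nu}\times_BZ$ of $X$ and $Y$. Lemma \ref{lem:katz} gives $E_{\psi_0}(\gamma_\CC)=0$. This is the desired identity, multiplied by the same polynomial in $uv$.
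\end{proof}

\begin{cor}\label{cor:independent}
The function $\Est(X,\alpha)_Z$ does not depend on $(\widetilde X,D)$.
\end{cor}

\begin{proof}
The function is additive in $Z$, so we may assume that $\omega_X$ is trivial. Two resolutions agree on a dense open subset. Hence, for $R$ large enough, they give the same integrals $I_X(b)$.
\end{proof}

\section{Fourier--Mukai kernels on torsors}\label{sec:kernels}

The results of this section are twisted versions of results of Mukai \cite{Mukai1,Mukai2} and Orlov \cite{OrlovAbelian}; see also \cite{Polishchuk,AKW}. The first lemma is an instance of Rouquier's invariance of the connected group of autoequivalences \cite{Rouquier}. We include proofs of what we need.

Let $k$ be a field of characteristic zero. Let $T,T'$ be torsors under abelian varieties $A,A'$ over $k$, and let
\[\Phi\colon D^b(T,\alpha)\to D^b(T',\beta)\]
be an equivalence with kernel $\cP$. Comparing Serre functors, we see that $T$ and $T'$ have the same dimension $d$. We identify $\hat A'$ with $\Pic^0_{T'/k}$, and we write $\cP_x=\Phi(\cO_x)$ for $x\in T(\bar k)$.

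\begin{lem}\label{lem:phi}
There is a homomorphism $\phi\colon\hat A'\to A$ over $k$ such that
\begin{equation}\label{eq:phi}
\cP_{x+\phi(\xi)}\simeq\cP_x\otimes\xi\qquad\text{for all }x\in T(\bar k),\ \xi\in\hat A'(\bar k).
\end{equation}
Over $\bar k$, the kernel of the family of autoequivalences $\Theta_\xi=\Phi^{-1}\circ(-\otimes\xi)\circ\Phi$ is a twisted line bundle on the graph $\{(x,x+\phi(\xi),\xi)\}\subset T\times T\times\hat A'$.
\end{lem}

\begin{proof}
Property \eqref{eq:phi} determines $\phi$, which is therefore Galois equivariant. So we may assume that $k=\bar k$, $T=A$ and $T'=A'$.

The locus of pairs $(x,\xi)$ such that $\Theta_\xi(\cO_x)$ is a sheaf of length one is open, and the kernel of the family is a flat sheaf over it; cf.\ \cite[Lem. 3.31]{Huybrechts}. This locus contains $A\times\{0\}$, hence $A\times U$ for some open neighbourhood $U$ of $0$. As $\Theta_{\xi+\xi'}\simeq\Theta_\xi\circ\Theta_{\xi'}$ and $U+U=\hat A'$, it is the whole of $A\times\hat A'$.

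A flat family of twisted sheaves of length one is a twisted line bundle on the graph of a morphism. We obtain a morphism $A\times\hat A'\to A$ which sends $(x,0)$ to $x$. It is then a homomorphism, of the form $(x,\xi)\mapsto x+\phi(\xi)$.
\end{proof}

Let $\phi'\colon\hat A\to A'$ be the homomorphism attached in the same way to $\Phi^{-1}$.

\begin{prop}\label{prop:support}
There are smooth surjective morphisms $T\to\bar T\leftarrow T'$ over $k$, whose fibres are torsors under abelian varieties, such that $\cP$ is a shift of a twisted vector bundle on $T\times_{\bar T}T'$. This bundle induces an equivalence between the twisted derived categories of the generic fibres over $\bar T$.
\end{prop}

\begin{proof}
All the constructions below are Galois equivariant, so for the first assertion we may assume that $k=\bar k$, $T=A$ and $T'=A'$. Let $C$ be the identity component of $\ker\phi$, of dimension $c$. Let $\pi'\colon A'\to\hat C$ be the dual of the inclusion $C\subseteq\hat A'$. It is surjective with connected fibres of dimension $d-c=\dim\im\phi$.

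\emph{Step 1: the support.} Let $\cU$ be the Poincar\'e bundle on $A'\times C$. By Lemma \ref{lem:phi} there are a line bundle $\mathcal L$ on $A\times C$ and an isomorphism
\[\cP\otimes\cU\simeq\cP\otimes\mathcal L\qquad\text{on }A\times A'\times C.\]
If $(x,y)$ lies in the support of $\cP$, then $\mathcal L_x\simeq\cU_y$. So $\mathcal L$ defines a morphism $\pi\colon A\to\hat C$, and the support is contained in $W=A\times_{\hat C}A'$.

Let $\cH$ be a cohomology sheaf of $\cP$. Apply the top direct image $R^c$ along $C$ to the isomorphism $\cH\otimes\cU\otimes\mathcal L^{-1}\simeq\cH\boxtimes\cO_C$. This functor commutes with base change and with tensor products by sheaves from the base, and it sends the Poincar\'e bundle on $\hat C\times C$ to $\cO_0$. Hence $\cH$ is locally isomorphic to $\cH\otimes\cO_W$, so it is an $\cO_W$-module. In the same way, the cohomology sheaves of $\cP_x$ are modules on the smooth fibre $W_x$.

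\emph{Step 2: homogeneity.} For $\eta\in\hat A$, the autoequivalence $\Phi\circ(-\otimes\eta)\circ\Phi^{-1}$ fixes $\cP_x$ up to isomorphism. By Lemma \ref{lem:phi}, it is the translation by $\phi'(\eta)$ combined with a twisted line bundle. So the support of $\cP_x$ is invariant under $\im\phi'$, and $\dim\im\phi'\leq\dim\im\phi$. By symmetry equality holds. Therefore $\im\phi'$ acts transitively on $W_x$. It follows that the sheaves $\cH^i=\cH^i(\cP_x)$ are locally free on $W_x$, and that the untwisted bundles $\mathcal Hom(\cH^i,\cH^{i'})$ are translation invariant.

\emph{Step 3: concentration in one degree.} Let $i$ and $i'$ be the largest and the smallest degree in which $\cP_x$ has cohomology. A nonzero translation invariant bundle contains an algebraically trivial line bundle \cite[Thm 4.17]{Mukai1}. So there is a nonzero map $\cH^i\to\cH^{i'}\otimes\xi$ for some $\xi\in\hat A'$. It gives a nonzero element of
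\[\Ext^{i'-i}(\cP_x,\cP_x\otimes\xi)=\Ext^{i'-i}(\cO_x,\cO_{x+\phi(\xi)}),\]
which forces $i=i'$. This degree is locally constant in $x$. After a shift, $\cP$ is a sheaf on $W$, flat over $A$, with locally free fibres. Hence it is locally free on $W$.

The fibre of $\pi$ over $\pi'(y)$ is the support of the nonzero indecomposable object $\Phi^{-1}(\cO_y)$. So $\pi$ is surjective with connected fibres. Up to translation it is a homomorphism, so it is smooth. We take $\bar T=T'/\ker\pi'$.

Finally, the derived category of the generic fibre over $\bar T$ is the Verdier quotient by the complexes whose support does not dominate $\bar T$. Both $\Phi$ and $\Phi^{-1}$ preserve this condition, which proves the second assertion.
\end{proof}

\begin{prop}\label{prop:heisenberg}
Suppose that $\cP$ is a twisted vector bundle of rank $r$ on $T\times T'$. Then $\phi$ and $\phi'$ are isogenies of degree $r^2$. There is a finite subgroup $\Sigma\subset\hat A\times\hat A'$, defined over $k$, such that
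\[\mathcal End(\cP)_{\bar k}\simeq\bigoplus_{\sigma\in\Sigma(\bar k)}\sigma,\]
and the two projections map $\Sigma$ isomorphically onto $\ker\phi'$ and $\ker\phi$.
\end{prop}

\begin{proof}
We work over $\bar k$. Taking determinants in \eqref{eq:phi}, we see that $\ker\phi$ is killed by $r$, so $\phi$ is an isogeny. Its differential is the Kodaira--Spencer map
\[H^1(T',\cO)\to\Ext^1(\cP_x,\cP_x)\simeq\Ext^1(\cO_x,\cO_x).\]
Hence $H^*(T',\cO)\to\Ext^*(\cP_x,\cP_x)$ is an isomorphism of exterior algebras.

Choose isomorphisms $\cP_x\otimes\xi\simeq\cP_x$ for $\xi\in\ker\phi$. They define a map
\[\bigoplus_{\xi\in\ker\phi}\xi\to\mathcal End(\cP_x).\]
After tensoring with any element of $\hat A'$, this map is an isomorphism on cohomology. Indeed, for elements of $\ker\phi$ we have just shown it, and for the other elements both sides vanish, by \eqref{eq:phi}. By Mukai's equivalence \cite{Mukai2}, the map is an isomorphism. In particular $\deg\phi=r^2$.

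By Grauert's theorem, $\mathcal End(\cP)=\bigoplus_{\xi\in\ker\phi}\eta_\xi\boxtimes\xi$, where $\eta_\xi$ is the line bundle on $T$ with fibres $\Hom(\cP_x\otimes\xi,\cP_x)$. Composition gives $\eta_\xi\otimes\eta_{\xi'}\simeq\eta_{\xi+\xi'}$. So the pairs $(\eta_\xi,\xi)$ form a finite subgroup $\Sigma\subset\hat A\times\hat A'$, which is Galois invariant by Krull--Schmidt. The same argument for $\Phi^{-1}$, whose kernel is $\cP^\vee[d]$, shows that $\Sigma$ maps isomorphically onto $\ker\phi'$.
\end{proof}

\section{A Gauss sum}\label{sec:gauss}

Let $\cA_0$ be a central simple $F$-algebra of degree $r$. Let $M$ be a finite commutative group scheme over $F$ acting on $\cA_0$, such that $\cA_0\otimes\bar F$ is the regular representation of $M_0=M(\bar F)$. Then $M\subset\cA_0^\times/\Gm$, and we obtain a central extension of $M$ by $\Gm$.

The commutator pairing of this extension is nondegenerate. Indeed, an element of its radical lifts to an $M_0$-invariant element of $\cA_0\otimes\bar F$, which is a scalar. Thus the lifts of the elements of $M_0$ span the distinct eigenlines of $M_0$, and form a basis of $\cA_0\otimes\bar F$.

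For $h\in H^1(F,M)$, let $Q(h)\in\Br(F)$ be the class of the twist of $\cA_0$ by $h$. Up to sign, $Q-Q(0)$ is the connecting map of the central extension \cite[I.5.7]{Serre}. By a theorem of Zarhin \cite{Zarhin} (see also \cite{PR}), the function
\[\langle h,h'\rangle=Q(h+h')-Q(h)-Q(h')+Q(0)\]
is, up to sign, the cup product for the commutator pairing. By local duality \cite[I.2.3]{Milne}, it is a perfect bilinear pairing. Set
\[N(r)=r^3\cdot(r^2)!.\]

\begin{prop}\label{prop:gauss}
If $q\equiv1\bmod N(r)$, then
\[\sum_{h\in H^1(F,M)}\ee(Q(h))=|M(F)|.\]
\end{prop}

\begin{proof}
Write $N=N(r)$ and $\Gamma=\operatorname{Gal}(\bar F/F)$. Note that $p\nmid N$ and $\mu_N\subset F$.

\emph{Step 1: twists as homomorphisms.} Identify $\cA_0\otimes\bar F$ with the matrix algebra $\operatorname{Mat}_r(\bar F)$. An element of $\mathrm{PGL}_r(\bar F)$ which centralises $M_0$ lifts to an eigenvector of $M_0$, so it lies in $M_0$. Hence the normaliser $G$ of $M_0$ is finite, and its preimage $\widetilde G\subset\mathrm{SL}_r(\bar F)$ has order dividing $N$. By Brauer's theorem on splitting fields, we may choose the identification so that $\widetilde G\subset\mathrm{SL}_r(F)$.

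The $F$-structure of $\cA_0$ is given by a cocycle $\rho_0\colon\Gamma\to\mathrm{PGL}_r(\bar F)$. As $M$ is defined over $F$, the cocycle takes values in $G$. As $\Gamma$ acts trivially on $G$, it is a homomorphism. The map $c\mapsto c\rho_0$ identifies $Z^1(\Gamma,M)$ with the set of homomorphisms $\rho\colon\Gamma\to G$ which agree with $\rho_0$ modulo $M_0$. Up to a universal sign, $Q(c)$ is the obstruction in $H^2(\Gamma,\mu_r)\subset\Br(F)$ to lifting $\rho$ to $\widetilde G$.

\emph{Step 2: the obstruction is a commutator.} The tame quotient of $\Gamma$ has generators $\sigma,\tau$ with $\sigma\tau\sigma^{-1}=\tau^q$. Since $q\equiv1\bmod N$, every homomorphism $\Gamma\to G$ factors through the quotient $\bar\Gamma\simeq(\ZZ/N)^2$ generated by $\sigma$ and $\tau$. So it is the same as a pair $(s,t)$ of commuting elements of $G$.

For $\zeta\in\mu_r$, let $\bar\Gamma_\zeta$ be the central extension of $\bar\Gamma$ by $\mu_r$ in which $\sigma,\tau$ have lifts of order $N$ with commutator $\zeta$. It is given by a bilinear cocycle. Inflating its class, we get a homomorphism
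\[\iota\colon\mu_r\to\Br(F).\]
This homomorphism is injective. Indeed, if $\iota(\zeta)=0$, then $\Gamma\to\bar\Gamma$ lifts to $\bar\Gamma_\zeta$. The lift is tame, and the image of $\tau$ is killed by $N$, hence by $q-1$. So the images of $\sigma$ and $\tau$ commute, and $\zeta=1$.

Let $\tilde s,\tilde t\in\widetilde G$ be lifts of $s,t$. Since $\tilde s^N=\tilde t^N=1$, the pullback of $\widetilde G$ to $\bar\Gamma$ is $\bar\Gamma_{[\tilde s,\tilde t]}$. Therefore $Q(c)=\pm\iota([\tilde s,\tilde t])$.

\emph{Step 3: a trace.} Let $(s_0,t_0)$ correspond to $\rho_0$. The lifts $\tilde t$ of the elements of $t_0M_0$ form a basis of $\operatorname{Mat}_r(F)$. For $s\in s_0M_0$, the operator $\Ad(s)$ permutes the lines spanned by this basis. Its trace is the sum of the scalars $[\tilde s,\tilde t]$ over the elements $t\in t_0M_0$ commuting with $s$. On the other hand, $\sum_{s\in s_0M_0}\Ad(s)$ is $r^2$ times a projection onto the scalar matrices. Hence
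\[\sum_{\substack{s\in s_0M_0,\ t\in t_0M_0\\ st=ts}}[\tilde s,\tilde t]=r^2\qquad\text{in }\QQ(\mu_r).\]
The injective character $\ee\circ(\pm\iota)$ of $\mu_r$ extends to an embedding of $\QQ(\mu_r)$ in $\CC$. So the sum of $\ee(Q(c))$ over $Z^1(\Gamma,M)$ is $r^2$. Each cohomology class contains $r^2/|M(F)|$ cocycles, and the proposition follows.
\end{proof}

\section{T-duality over a local field}\label{sec:local}

\subsection{Volumes of abelian varieties}
We use Tate's duality between $H^1(F,A)$ and $\hat A(F)=\Ext^1(A,\Gm)$ for an abelian variety $A$ over $F$ \cite[I.3.4]{Milne}. We also use that
\begin{equation}\label{eq:euler}
|H^1(F,M)|=|M(F)|^2
\end{equation}
if $M$ is finite, of order prime to $p$, and isomorphic to its Cartier dual \cite[I.2.3, I.2.8]{Milne}.

Fix a nonzero invariant top form $\omega$ on $A$. Let $C$ be an abelian variety with an isogeny $A\to C$ of degree prime to $p$. We equip $C$, and all torsors under $C$, with the measure of the invariant form which pulls back to $\omega$. This measure does not depend on the isogeny. Indeed, an isogeny $A\to A$ acts on $\omega$ by an algebraic integer which divides a power of its degree. Let $\vol(C)$ be the volume of $C(F)$. For an isogeny $\lambda\colon C\to C'$ of degree prime to $p$, the change of variables formula gives
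\begin{equation}\label{eq:volume}
\frac{\vol(C')}{\vol(C)}=\frac{|C'(F)/\lambda C(F)|}{|\ker\lambda(F)|}.
\end{equation}
The following lemma is due to \cite{GWZ}.

\begin{lem}\label{lem:selfdual}
If $C$ has a polarisation $\lambda$ of degree prime to $p$, then $\vol(C)=\vol(\hat C)$.
\end{lem}

\begin{proof}
The group $H^1(F,\ker\lambda)$ is an extension of $H^1(F,C)[\lambda]$ by $\hat C(F)/\lambda C(F)$. As $\lambda$ is its own dual, these two groups are dual to each other. By \eqref{eq:euler}, both have order $|\ker\lambda(F)|$. We conclude by \eqref{eq:volume}.
\end{proof}

\subsection{The local identity}

\begin{thm}[Local T-duality]\label{thm:local}
Let $T,T'$ be torsors under abelian varieties $A,A'$ over $F$. Let $D^b(T,\alpha)\simeq D^b(T',\beta)$ be an equivalence whose kernel $\cP$ is a twisted vector bundle of rank $r$ on $T\times T'$. Suppose that $q\equiv1\bmod N(r)$, and that $A$ and $A'$ have polarisations of degree prime to $p$. Let $\lambda\colon A\to A'$ be an isogeny of degree prime to $p$, and let $\omega,\omega'$ be nonzero invariant top forms with $\omega=\lambda^*\omega'$. Then
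\[\int_{T(F)}\ee(\alpha(x))\,|\omega|=\int_{T'(F)}\ee(\beta(y))\,|\omega'|.\]
\end{thm}

\begin{proof}
If neither torsor has a rational point, both sides vanish.

\emph{Case 1: exactly one torsor has a rational point.} By symmetry, assume that $T'(F)=\emptyset$. We must show that the left hand side vanishes.

A point $\xi\in\hat A'(F)=\Pic^0_{T'/F}(F)$ is represented by a line bundle $L$ on $T'$ twisted by a class $o(\xi)\in\Br(F)$. Suppose that $o(\xi)=0$. Then the complement of the zero section in $L$ is a torsor under the extension of $A'$ by $\Gm$ defined by $\xi$, and it lifts $T'$. So $\xi$ and $[T']$ are orthogonal for Tate's pairing. Since $[T']\neq0$, we can therefore choose $\xi$ with $o(\xi)\neq0$.

Let $x\in T(F)$ and $x'=x+\phi(\xi)$. By \eqref{eq:phi}, the space $\Hom(\cP_x\otimes L,\cP_{x'})$ is a twisted $F$-vector space of dimension one. Its twist $\alpha(x)-\alpha(x')-o(\xi)$ must then vanish. Hence translation by $\phi(\xi)$ preserves the measure and multiplies the integrand by the constant $\ee(-o(\xi))\neq1$. So the integral is zero.

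\emph{Case 2: both torsors have rational points.} Identify $T=A$ and $T'=A'$. The Azumaya algebra $\cA=\mathcal End(\cP)$ has class $\beta-\alpha$. Let $\Sigma$ be as in Proposition \ref{prop:heisenberg}, and let $\varrho\colon\widetilde A\to A\times A'$ be the isogeny dual to the quotient by $\Sigma$. Its kernel $M$ is the Cartier dual of $\Sigma$.

The bundle $\varrho^*\cA$ is trivial, so $\varrho^*\cA=\cA_0\otimes\cO$ for a central simple algebra $\cA_0$. The group $M$ acts on $\cA_0$ by deck transformations. By Proposition \ref{prop:heisenberg}, each character occurs once over $\bar F$. We are thus in the setting of Section \ref{sec:gauss}.

Set $H=H^1(F,M)$ and $h_0=|M(F)|$. The fibre of $\cA$ at a rational point $(x,y)$ is the twist of $\cA_0$ by the torsor $\varrho^{-1}(x,y)$. The class of this torsor is $\delta(x)+\delta'(y)$, for homomorphisms $\delta\colon A(F)\to H$ and $\delta'\colon A'(F)\to H$. Therefore
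\begin{equation}\label{eq:split}
Q(\delta(x)+\delta'(y))=\beta(y)-\alpha(x).
\end{equation}

Let $H_1$ and $H_2$ be the images of $\delta$ and $\delta'$. Since $\Sigma\simeq\ker\phi'$, the restriction of $\varrho$ to $A\times\{0\}$ is the isogeny $\hat A'\to A$ dual to $\phi'$. Likewise, its restriction to $\{0\}\times A'$ is the isogeny $\hat A\to A'$ dual to $\phi$. By \eqref{eq:volume} and Lemma \ref{lem:selfdual},
\begin{equation}\label{eq:orders}
|H_1|=h_0\,\frac{\vol(A)}{\vol(A')},\qquad|H_2|=h_0\,\frac{\vol(A')}{\vol(A)}.
\end{equation}
Equation \eqref{eq:split} gives $\langle H_1,H_2\rangle=0$. Equations \eqref{eq:euler} and \eqref{eq:orders} give $|H_1||H_2|=|H|$. So $H_2=H_1^\perp$. Using Proposition \ref{prop:gauss}, we obtain
\begin{align*}
\sum_{h\in H_2}\ee(Q(h))&=\frac1{|H_1|}\sum_{h'\in H_1}\ \sum_{h\in H}\ee\big(Q(h)+\langle h,h'\rangle\big)\\
&=\frac1{|H_1|}\sum_{h'\in H_1}\ee\big(Q(0)-Q(h')\big)\sum_{h\in H}\ee\big(Q(h+h')\big)\\
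&=\frac{h_0}{|H_1|}\sum_{h'\in H_1}\ee\big(Q(0)-Q(h')\big).
\end{align*}
By \eqref{eq:split}, we have $\beta(y)=\alpha(0)+Q(\delta'(y))$ and $\alpha(x)=\alpha(0)+Q(0)-Q(\delta(x))$. Together with \eqref{eq:orders}, this yields
\begin{align*}
\int_{A'(F)}\ee(\beta(y))\,|\omega'|&=\frac{\vol(A')}{|H_2|}\sum_{h\in H_2}\ee\big(\alpha(0)+Q(h)\big)\\
&=\frac{\vol(A)}{|H_1|}\sum_{h'\in H_1}\ee\big(\alpha(0)+Q(0)-Q(h')\big)=\int_{A(F)}\ee(\alpha(x))\,|\omega|.\qedhere
\end{align*}
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By additivity in $Z$, we may assume that $B$ is affine and that $\omega_X,\omega_Y$ are generated by forms $\Omega_X,\Omega_Y$. Denote by $f,g$ the maps to $B$, and fix resolutions $\widetilde X,\widetilde Y$ as in Section \ref{sec:stringy}.

By Proposition \ref{prop:support}, after replacing $K$ with $K(\bar T)$ we may assume that the kernel $\cP$ is a twisted vector bundle of some rank $r$ on $T\times T'$. By Proposition \ref{prop:heisenberg}, the abelian varieties $A$ and $A'$ are isogenous. Choose an isogeny $\lambda\colon A\to A'$, polarisations of $A$ and $A'$, and nonzero invariant top forms with $\omega=\lambda^*\omega'$.

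Choose a smooth variety $S$ with function field $K$ and a morphism $S\to B$, such that all these data extend over $S$. Denote the extended torsors by $\mathcal T,\mathcal T'\to S$. The isomorphisms which exhibit $\cP^\vee[d]$ as the inverse of $\cP$ extend too, after shrinking $S$. Then $\cP$ induces an equivalence on every fibre.

\emph{Step 1: the volume forms correspond.} As $X$ has canonical singularities, $\Omega_X$ is regular on $\widetilde X$. As $\widetilde X$ is proper over $B$, the birational map $\mathcal T\dashrightarrow\widetilde X$ is defined in codimension one. So $\Omega_X$ is regular on $\mathcal T$. The same holds for $Y$. Hence
\[\Omega_X=\theta\wedge\omega,\qquad\Omega_Y=\theta'\wedge\omega'\]
for top forms $\theta,\theta'$ on $S$. Let $\varphi=\theta/\theta'\in K$.

For a relatively compact euclidean open set $U\subset B$, integration along the fibres over $S$ gives
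\[\int_{g^{-1}(U)}|\varphi\,\Omega_Y|^2=\frac1{\deg\lambda}\int_{f^{-1}(U)}|\Omega_X|^2<\infty.\]
So $\varphi$ has no poles on the smooth locus of $Y$. By normality it is regular on $Y$, hence integral over $\cO(B)$. By symmetry $\varphi^{-1}$ is integral over $\cO(B)$, so $\varphi$ is a unit on $Y$. Replacing $\Omega_Y$ with $\varphi\,\Omega_Y$, we may assume that $\theta=\theta'$.

\emph{Step 2: spreading out.} Choose models over a ring $R$ as in Section \ref{sec:integrals}, and descend to $R$ all the data over $S$. Enlarging $R$, we arrange the following.
\begin{itemize}
\item The integer $N(r)$ and the degrees of $\lambda$ and of the polarisations are invertible in $R$, and $\mu_{N(r)}\subset R$.
\item The $B$-schemes $\widetilde X$ and $\mathcal T$ have a common open subscheme, dense in every fibre over $R$, on which the Brauer classes and the top forms agree. The same holds for $\widetilde Y$ and $\mathcal T'$.
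\end{itemize}

\emph{Step 3: integration along the fibres.} Fix $R\to\cO_F$ and $\ee$. Then $q\equiv1\bmod N(r)$, and Theorem \ref{thm:local} gives
\begin{equation}\label{eq:fibres}
\int_{\mathcal T_s(F)}\ee(\alpha(x))\,|\omega|=\int_{\mathcal T'_s(F)}\ee(\beta(y))\,|\omega'|\qquad\text{for all }s\in S(F).
\end{equation}
For $b\in B(\kappa)$, let $S_b\subseteq S(F)$ be the preimage of $\Delta_b$. Up to negligible sets, the domain of the integral $I_X(b)$ is the preimage of $S_b$ in $\mathcal T(F)$. It has finite measure, so Fubini's theorem applies and gives
\[I_X(b)=\int_{s\in S_b}\bigg(\int_{\mathcal T_s(F)}\ee(\alpha(x))\,|\omega|\bigg)|\theta|.\]
The same formula holds for $Y$, with the same form $\theta$. By \eqref{eq:fibres} we get $I_X(b)=I_Y(b)$, and we conclude by Proposition \ref{prop:comparison}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The classes $\alpha,\beta$ are unramified, so the equality of the Hodge numbers follows from Theorem \ref{thm:main}.

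For the first assertion, apply the previous proof over a finite affine cover of $B$, with $\widetilde X=X$, $\widetilde Y=Y$, empty divisors, and a common ring $R$. Proposition \ref{prop:integral} reads $I_X(b)=q^{-n}\#X_b(\kappa)$. So
\[\#X_b(\kappa)=\#Y_b(\kappa)\qquad\text{for all }R\to\kappa\text{ and }b\in B(\kappa).\]
Over any closed point of $\operatorname{Spec}R$, the complexes $Rf_*\overline\QQ_\ell$ and $Rg_*\overline\QQ_\ell$ thus have the same trace functions over all finite extensions. Hence they have the same class in the Grothendieck group \cite[Thm 1.1.2]{Laumon}.

Both complexes are pure of weight zero, so their $i$-th perverse cohomology sheaves are pure of weight $i$. Separating the weights, we see that these sheaves have isomorphic semisimplifications for each $i$. Over $\bar\kappa$, a pure complex is a direct sum of shifted simple perverse sheaves \cite[5.3.8, 5.4.5]{BBD}. So the two complexes are isomorphic over $\bar\kappa$. For $R$ large enough, the comparison of \cite[\S6.1]{BBD} transports this isomorphism to the complex variety $B$.
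\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torsor}]
The twisted universal bundle defines a functor $D^b(T)\to D^b(\hat A,\beta_T)$. Over $\bar K$ it is Mukai's equivalence \cite{Mukai2}. So $(X,0)$ and $(Y,\beta_T)$ are T-dual, which gives (1).

For (2), let $T'$ be the second torsor. Each of $T,T'$ is a multiple of the other, so there are morphisms $T\to T'$ and $T'\to T$. Spread them out over $S$. Then $\mathcal T_s$ has a rational point if and only if $\mathcal T'_s$ has one, and in this case both are isomorphic to $A_s$. Hence \eqref{eq:fibres} holds with $\alpha=\beta=0$ and $\lambda=\mathrm{id}$. The rest of the proof of Theorem \ref{thm:main} applies unchanged. This is the argument used in \cite{GWZ} for the independence of the degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:partners}]
We use the method of Toda \cite{Toda}. Let $\varepsilon=\pm1$ be such that $L^\varepsilon$ is ample. Then $B=\operatorname{Proj}\bigoplus_lH^0(X,\omega_X^{\varepsilon l})$. An equivalence $\Phi\colon D^b(X)\to D^b(Y)$ induces a graded ring isomorphism
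\[\bigoplus_lH^0(X,\omega_X^{\varepsilon l})\simeq\bigoplus_lH^0(Y,\omega_Y^{\varepsilon l}).\]
By construction, it is compatible with the natural transformations $s_{\mathcal F}\colon\mathcal F\to\mathcal F\otimes\omega^{\varepsilon l}$ defined by the sections $s$; see \cite[Prop. 6.1]{Huybrechts} and \cite{Toda}.

Let $l\gg0$, and suppose that all sections of $\omega_Y^{\varepsilon l}$ vanish at a point $y$. Then $s_{\mathcal F}=0$ for $\mathcal F=\Phi^{-1}(\cO_y)$ and all $s$ of degree $l$. This is impossible, as $\mathcal F\neq0$ and $\omega_X^{\varepsilon l}$ is globally generated. So we obtain a morphism $g\colon Y\to B$ with connected fibres. Ratios of sections of degrees $l+1$ and $l$ trivialise $\omega_Y$ locally over $B$. Thus $Y$ is Calabi--Yau over $B$.

The support of a complex $\mathcal F$ fails to dominate $B$ if and only if $s_{\mathcal F}=0$ for some nonzero section $s$. Hence $\Phi$ descends to an exact equivalence between the derived categories of the generic fibres. It is linear over $\CC(B)$, since every rational function is a ratio of sections. By Orlov's representability theorem \cite[Thm 5.14]{Huybrechts}, it is of Fourier--Mukai type.

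Over an algebraically closed field of characteristic zero, a Fourier--Mukai partner of an abelian variety is an abelian variety \cite{HN}. So the generic fibre of $g$ is a torsor under its Albanese variety. Therefore $(X,0)$ and $(Y,0)$ are T-dual, and Theorem \ref{thm:smooth} applies.
\end{proof}

\end{document}
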